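\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}

\title[Energy-critical gauge fields on domains]{Global well-posedness of the energy-critical Yang--Mills--Higgs equations on domains with perfectly conducting boundary}
\author{Claude}
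\date{Autonomous unpublished manuscript}
\keywords{Maxwell--Klein--Gordon equations, Yang--Mills--Higgs equations, null forms, energy-critical wave equations}

\begin{document}

\begin{abstract}
We consider a Maxwell or Yang--Mills field coupled to a scalar field in a smooth bounded domain of $\R^3$ with perfectly conducting boundary. We prove global well-posedness in the energy space for data of any size, for every compact gauge group, and for defocusing potentials up to the critical degree six. No convexity or concavity of the boundary is assumed. This extends theorems of Eardley--Moncrief, Klainerman--Machedon, and Keel from $\R^3$ to conducting cavities, and the theorem of Burq--Lebeau--Planchon from scalar fields to gauge fields. The main step is a null form estimate which is valid in the presence of gliding rays. It rests on the observation that a correlation of three resonant waves is almost harmonic in a translation parameter.
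\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^3$ be a bounded domain with smooth boundary and outer unit normal $\nu$. We study gauge fields in $\Omega$ which interact with a charged scalar field. Let $G\subseteq O(n_0)$ be a closed subgroup, let its Lie algebra $\g$ carry an invariant inner product, and let $W\subseteq\R^{n_0}$ be an invariant subspace. Every orthogonal representation of a compact Lie group arises in this way. The unknowns are the \emph{gauge potential} and \emph{electric field} $(A,E):\R\times\Omega\to\g^3\times\g^3$, and the \emph{Higgs field} and its \emph{momentum} $(\phi,\pi):\R\times\Omega\to W\times W$. In the temporal gauge, the Yang--Mills--Higgs system is
\begin{equation}\label{eq:YMH}
\left\{\begin{aligned}
\partial_tA_j&=E_j, &\quad \partial_tE_j&=D_kF_{kj}-\phi\diamond D_j\phi, &\quad D_jE_j+\phi\diamond\pi=0,\\
\partial_t\phi&=\pi, & \partial_t\pi&=D_kD_k\phi-V'(\phi).
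\end{aligned}\right.
\end{equation}
Here $F_{jk}=\partial_jA_k-\partial_kA_j+[A_j,A_k]$ and $D_j=\partial_j+A_j$, where $\g$ acts on itself by the bracket. Repeated indices are summed, and $\phi\diamond\psi\in\g$ is defined by $\langle\phi\diamond\psi,\xi\rangle=\langle\psi,\xi\phi\rangle$ for $\xi\in\g$. The last equation in the first line is the \emph{Gauss law}. The potential $V$ is a $G$-invariant polynomial on $W$ such that
\begin{equation}\label{eq:V}
\begin{aligned}
&\text{either }\deg V\le4\text{ and $V$ is bounded below,}\\
&\text{or }\deg V=6\text{ and the leading part of $V$ is positive definite.}
\end{aligned}
\end{equation}
The second case is energy-critical. For $G=SO(2)$ and $W=\R^2$, \eqref{eq:YMH} is the Maxwell--Klein--Gordon system.

We impose the boundary conditions
\begin{equation}\label{eq:BC}
A\times\nu=0,\qquad\phi=0\qquad\text{on }\partial\Omega.
\end{equation}
They imply the \emph{perfectly conducting boundary conditions} $E\times\nu=0$ and $B\cdot\nu=0$, where $B=(F_{23},F_{31},F_{12})$. The conserved energy is $\int_\Omega e\,dx$ with
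\[
e=\tfrac12\big(|E|^2+|B|^2+|\pi|^2+|D\phi|^2\big)+V(\phi).
\]
After adding a constant, we may suppose that $V\ge0$, and that $V\ge c|\phi|^6$ if $\deg V=6$.

We write $U=(Z,P)$ with $Z=(A,\phi)$ and $P=(E,\pi)$. Let $\mathbf H^0=L^2(\Omega)$. For $k=1,2$, let $\mathbf H^k$ consist of the pairs in $H^k(\Omega)$ which satisfy \eqref{eq:BC}, and set
\[
\cH^k=\{U\in\mathbf H^k\times\mathbf H^{k-1}: D_jE_j+\phi\diamond\pi=0\}.
\]
The norm of $H^k\times H^{k-1}$ is denoted by $\|\cdot\|_{\cH^k}$. We call $\cH^1$ the energy space, and we call a solution in $C(I;\cH^2)$ \emph{regular}.

\medskip

We recall what is known. On $\R^3$, global existence of regular solutions is due to Eardley--Moncrief \cite{EM}; see Chru\'sciel--Shatah \cite{CS} for curved space-times. Klainerman--Machedon \cite{KM2,KM3} reached the energy space for the Maxwell--Klein--Gordon and Yang--Mills equations with their null form estimates \cite{KM1}; see also Tao \cite{Tao} and Oh \cite{Oh}. Keel \cite{Keel} treated the critical Higgs potential, after the work of Grillakis \cite{Gr} and Shatah--Struwe \cite{ShS} on the scalar quintic equation.

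On general domains, the scalar quintic equation was solved by Burq--Lebeau--Planchon \cite{BLP}, and by Burq--Planchon \cite{BP} under Neumann conditions. Blair--Smith--Sogge \cite{BSS} enlarged the range of Strichartz estimates. Our starting point is the work of Burq--Schippa \cite{BS}, who obtained this range, up to endpoints, for Maxwell equations with perfectly conducting boundary and prescribed currents. For gauge fields coupled to matter in a bounded domain, Schwarz--\'Sniatycki \cite{SchS} proved local existence under the MIT bag conditions. We know of no earlier global well-posedness result for \eqref{eq:YMH}, \eqref{eq:BC} with large data, even for the Maxwell--Klein--Gordon system with $V=0$.

Strichartz estimates alone do not settle this problem, since equations of the form $\Box u=u\,\partial u$ can be ill-posed in $H^1(\R^3)$ (Lindblad \cite{Li}). One has to use the null structure. Smith--Sogge \cite{SmS} proved null form estimates outside strictly convex obstacles by means of the Melrose--Taylor parametrix. Every bounded domain, however, has gliding rays, and these already destroy part of the Euclidean Strichartz estimates (Ivanovici \cite{Iv}). Moreover, the reflection which removes the boundary from the linear problem in \cite{BS} does not respect the quadratic terms of \eqref{eq:YMH}.

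Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Omega\subseteq\R^3$ be a smooth bounded domain, and let $V$ satisfy \eqref{eq:V}.
\begin{enumerate}
\item[(a)] For every $U_0\in\cH^2$, the system \eqref{eq:YMH}, \eqref{eq:BC} has a unique solution $U\in C(\R;\cH^2)$ with $U(0)=U_0$.
\item[(b)] The set $\cH^2$ is dense in $\cH^1$. For every $T<\infty$, the map $U_0\mapsto U$ has a unique continuous extension $\cH^1\to C([-T,T];\cH^1)$, and this extension is locally Lipschitz. Its values solve \eqref{eq:YMH} in the sense of distributions, conserve energy, and satisfy $\phi\in L^5([-T,T];L^{10}(\Omega))$.
\end{enumerate}
\end{theorem}

Uniqueness in (b) is thus asserted among limits of regular solutions, as in \cite{Oh}. We do not claim unconditional uniqueness in $C(\R;\cH^1)$. For trivial $G$, one recovers the global solutions of \cite{BLP}.

\medskip

To state the null form estimate, let $\cL=-\Delta$, with Dirichlet condition on scalars and with the conditions $u\times\nu=0$, $\dv u=0$ on $\partial\Omega$ on vector fields. Set $\Lambda=(1+\cL)^{1/2}$. With $\hat u$ denoting the Fourier transform in time, let
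\[
\|u\|_{X^{k,b}}^2=\int_\R\big\|\Lambda^k\big(1+\big||\tau|-\Lambda\big|\big)^b\hat u(\tau)\big\|_{L^2(\Omega)}^2\,d\tau .
\]
We define
\[
\cQ(u,v,w)=\int_\Omega(u\cdot\nabla v)\cdot w\,dx,
\]
where $u$ is a divergence-free vector field, and $v,w$ are both scalars or both vector fields. By a \emph{null form} $\cT(u_1,u_2,u_3)$ we mean one of the following:
\begin{itemize}
\item $\cQ(u_i,u_j,u_k)$, where $\{i,j,k\}=\{1,2,3\}$ and $u_j,u_k$ are scalars;
\item $\sum_{\sigma\in S_3}\sgn(\sigma)\,\cQ(u_{\sigma(1)},u_{\sigma(2)},u_{\sigma(3)})$, for three divergence-free vector fields.
\end{itemize}

\begin{theorem}[Null form estimate]\label{thm:null}
Let $\eta=\frac1{200}$, $b=\frac12+\eta$, and $b'=\frac12-2\eta$. On every smooth bounded domain, every null form satisfies
\[
\Big|\int_\R\cT(u_1,u_2,u_3)\,dt\Big|\lesssim\|u_1\|_{X^{1,b}}\|u_2\|_{X^{1,b}}\|u_3\|_{X^{0,b'}} .
\]
\end{theorem}

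The idea of the proof is as follows. If $(\Delta+\tau_i^2)f_i=0$ and $\tau_1+\tau_2+\tau_3=0$, then, up to boundary terms,
\[
H(y)=\int f_1(x+y/\tau_1)\,f_2(x-y/\tau_2)\,f_3(x)\,dx
\]
is harmonic in $y$. The null form is a first derivative of $H$ at $y=0$. So the gradient estimate for harmonic functions replaces the usual angular decomposition. The translations we need are much shorter than the thickness of a whispering gallery mode, and this makes the boundary terms small.

\medskip

\emph{Outline of the paper.} Section \ref{sec:red} reduces Theorem \ref{thm:main} to a local estimate in the energy space and to non-concentration of the potential energy. The latter is proved in Section \ref{sec:energy}. Section \ref{sec:prelim} contains the linear estimates, and Section \ref{sec:null} the proof of Theorem \ref{thm:null}. The local estimate is derived in Section \ref{sec:local}, in a variant of the Coulomb gauge which exists for large data. Appendix \ref{app} provides the local theory of regular solutions. Throughout, $\|\cdot\|_p$ is the $L^p$-norm in space.

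\section{Gauge fields on domains}\label{sec:red}

\subsection{Helmholtz decomposition and gauge transformations}

Let $\Delta_D$ be the Dirichlet Laplacian. On vector fields we set $\PP^\perp=\nabla\Delta_D^{-1}\dv$ and $\PP=1-\PP^\perp$. On scalars we set $\PP=1$. Then $\PP$ is the orthogonal projection onto divergence-free fields. It is bounded on $H^k$, $k\ge0$, and preserves \eqref{eq:BC}.

We use the following standard facts (cf. \cite[Chapter 5, \S9]{Tay}). The operator $\cL$ is self-adjoint and nonnegative, has compact resolvent, and commutes with $\PP$. The domain of $\Lambda$ on pairs is $\mathbf H^1$, and $\|u\|_{H^k}\lesssim_k\|\Lambda^ku\|_2$. The evolution equations take the form
\begin{equation}\label{eq:ZP}
\partial_tZ=P,\qquad\partial_tP=-\cL\PP Z+\cN(Z),
\end{equation}
where $\cN(Z)$ is a sum of terms $Z\,\partial Z$, terms cubic in $Z$, and $(0,-V'(\phi))$. The Gauss law is $\dv E=-\varrho(U)$ with $\varrho(U)=[A_j,E_j]+\phi\diamond\pi$.

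A map $g\in H^2(\Omega;G)$ acts by
\[
A^g=gAg^{-1}-(\nabla g)g^{-1},\qquad E^g=gEg^{-1},\qquad\phi^g=g\phi,\qquad\pi^g=g\pi .
\]
If $g=1$ on $\partial\Omega$, this action preserves $\cH^1$ and the energy. If $g$ is also smooth, it maps regular solutions to regular solutions. Kato's inequality $|\nabla|\phi||\le|D\phi|$ and Sobolev embedding give
\begin{equation}\label{eq:Kato}
\|\phi\|_6\lesssim\|D\phi\|_2,\qquad\|\phi\|_{H^1}\lesssim(1+\|A\|_3)\|D\phi\|_2\qquad(\phi\in H^1_0).
\end{equation}

\begin{lemma}\label{lem:phase}
The set $\cH^2$ is dense in $\cH^1$. For every $K$ there is $R_0$ with the following property: if $U\in\cH^1$ has energy at most $K$, then $\|U^g\|_{\cH^1}<R_0$ for some $g\in C^\infty(\overline\Omega;G)$ with $g=1$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Approximate $U\in\cH^1$ by finite sums $U_m$ of eigenfunctions of $\cL$. Then $\Gamma_m=\dv E_m+\varrho(U_m)\to0$ in $H^{-1}$. Solve $D_jD_j\omega_m=-\Gamma_m$ in $H^1_0$, where $D$ is formed with $A_m$. The solution is smooth, and $\|D\omega_m\|_2\to0$ by \eqref{eq:Kato}. Replacing $E_m$ by $E_m+D\omega_m$ gives an approximating sequence in $\cH^2$.

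For the second claim it suffices by \eqref{eq:Kato} to bound $A^g$. By approximation and nearest-point projection onto $G$, we may allow $g\in H^2$. Arguing by contradiction, it is enough to find such transformations along a subsequence of any sequence $A_m$ with curvatures bounded in $L^2$.

By Uhlenbeck's compactness theorem (\cite{Uh}; see \cite[Theorem A]{We} for manifolds with boundary), there are a subsequence and $g_m\in H^2(\Omega;G)$ such that $A_m^{g_m}$ is bounded in $H^1$. Since $A_m\times\nu=0$, we have $\nabla_{\tan}g_m=-(A_m^{g_m})_{\tan}\,g_m$ on $\partial\Omega$. Hence $g_m|_{\partial\Omega}$ is bounded in $W^{1,4}$, and then in $H^{3/2}$. A further subsequence converges uniformly on $\partial\Omega$. Thus, for $m\ge m_0$, we have $g_m=g_{m_0}\exp\xi_m$ on $\partial\Omega$, with $\xi_m$ bounded in $H^{3/2}(\partial\Omega;\g)$. Extend $\xi_m$ boundedly to $H^2(\Omega;\g)$ and let $h_m=g_{m_0}\exp\xi_m$. Then $h_m^{-1}g_m=1$ on $\partial\Omega$, and these maps transform $A_m$ into a bounded sequence in $H^1$.
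\end{proof}

\subsection{Reduction to a local estimate and non-concentration}

For an interval $I$, let
\[
\cS_U(I)=\|\phi\|_{L^5(I;L^{10})},\qquad\|U\|_I=\sup_I\|U(t)\|_{\cH^1}+\cS_U(I).
\]
We call $U$ \emph{admissible} on an interval if, on each compact subinterval $I$, it is a limit of regular solutions in $\|\cdot\|_I$. Admissible solutions solve \eqref{eq:YMH} in distributions and conserve energy. The two main steps are the following.

\begin{proposition}\label{prop:local}
For every $R_0$ there are $R,C,T,\epsilon>0$ such that the following holds. Let $U,U'$ be admissible on $I=[0,T']$, $T'\le T$, with initial data of $\cH^1$-norm less than $R_0$.
\begin{enumerate}
\item[(i)] If $\cS_U(I)<1$ or $\deg V\le4$, then $\sup_I\|U\|_{\cH^1}+\|\phi\|_{L^4(I;L^{12})}\le R$.
\item[(ii)] If $\cS_U(I),\cS_{U'}(I)<\epsilon$, then $\|U-U'\|_I\le C\|U(0)-U'(0)\|_{\cH^1}$.
\end{enumerate}
\end{proposition}

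\begin{proposition}\label{prop:nonconc}
Let $\deg V=6$, and let $U$ be admissible on $[0,T_*)$ with $T_*<\infty$. Then $\sup_{t<T_*}\|(|\phi(t)|-L)_+\|_6\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} from Propositions \ref{prop:local} and \ref{prop:nonconc}]
By time reversal it suffices to consider $t\ge0$.

\emph{Step 1: if $U$ is admissible on $[0,T_*)$, $T_*<\infty$, then $\|U\|_{[0,T_*)}<\infty$.} Take $R_0$ from Lemma \ref{lem:phase} for the energy of $U$. For $t_0$ close to $T_*$, choose $g$ with $\|U^g(t_0)\|_{\cH^1}<R_0$, and apply (i) to $U^g$. If $\deg V\le4$, the claim follows from $\cS_U^5\le\|\phi\|_{L^\infty L^6}\|\phi\|^4_{L^4L^{12}}$. If $\deg V=6$, we use
\[
|\phi|^5\le(2L)^5+2(|\phi|-L)_+|\phi|^4 .
\]
As long as $\cS_U([t_0,t])<1$, this gives
\[
\cS_U([t_0,t])^5\lesssim L^5(T_*-t_0)+R^4\sup_{t'<T_*}\|(|\phi(t')|-L)_+\|_6 .
\]
Choose first $L$ and then $t_0$ so that the resulting bound is at most $\frac12$. By continuity it holds up to $T_*$. By (i), $U^g$ and hence $U$ are bounded in $\cH^1$.

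\emph{Step 2: proof of (a).} Proposition \ref{prop:reg} provides a unique maximal regular solution. Suppose that its lifespan $T_*$ is finite. By Step 1, (ii) applies to $U$ and $U(\cdot+h)$, starting from a fixed time close to $T_*$. We divide by $h$ and let $h\to0$. This shows that $\|\partial_tU\|_{\cH^1}$ stays bounded, which contradicts Proposition \ref{prop:reg}.

\emph{Step 3: stability.} Let $U$ be admissible on a bounded interval $J$ which contains its left endpoint, with $\sup_J\|U\|_{\cH^1}\le R_0-1$ and $\cS_U(J)<\infty$. Split $J$ into finitely many intervals of length at most $T$ on which $\cS_U\le\epsilon/2$. We apply (ii) and a continuity argument on each of them in turn. We find $\delta>0$ such that every admissible solution on $J$ which starts $\delta$-close to $U$ has norm less than $R_0$ and satisfies $\cS<\epsilon$ on each subinterval. By (ii), these solutions depend on their data in a Lipschitz way with respect to $\|\cdot\|_J$. The number $\delta$ depends only on $R_0$ and the number of subintervals.

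\emph{Step 4: proof of (b).} Let $U_m$ be global regular solutions whose data converge in $\cH^1$. Consider the set of $t\ge0$ such that $(U_m)$ is Cauchy in $\|\cdot\|_{[0,t]}$. It contains $0$, and it is closed by Steps 1 and 3. If $t$ belongs to it, let $R_0=2+\sup_m\|U_m(t)\|_{\cH^1}$, and let $\delta$ be the constant of Step 3 for one subinterval. Fix $m_0$ with $\|U_m(t)-U_{m_0}(t)\|_{\cH^1}\le\delta$ for $m\ge m_0$. Step 3 applies to $U_{m_0}$ on $[t,t+h]$ for small $h>0$, so $t+h$ belongs to the set as well. Hence the set is $[0,\infty)$. By Step 3, the limit depends only on the limit of the data, and it does so in a locally Lipschitz way.
\end{proof}

\section{Energy estimates}\label{sec:energy}

We prove Proposition \ref{prop:nonconc} by the dilation argument of \cite{Gr,ShS}; see \cite{Keel} for gauge fields and \cite{BLP} for domains. In \cite{BLP} a boundary term is controlled by a trace estimate. We instead make the multiplier tangent to the boundary, so that no such term occurs.

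Let $U$ be a regular solution, and define
\begin{align*}
p_j&=\langle E_k,F_{jk}\rangle+\langle\pi,D_j\phi\rangle,\\
T_{jk}&=\langle F_{jl},F_{kl}\rangle-\langle E_j,E_k\rangle+\langle D_j\phi,D_k\phi\rangle
+\tfrac12\delta_{jk}\big(|E|^2-|B|^2+|\pi|^2-|D\phi|^2-2V\big).
\end{align*}
These densities are in $W^{1,1}$ on bounded time intervals, and \eqref{eq:YMH} gives
\begin{equation}\label{eq:cons}
\begin{gathered}
\partial_te=\partial_kp_k,\qquad\partial_tp_j=\partial_kT_{jk},\\
\partial_t\langle\phi,\pi\rangle-\partial_k\langle\phi,D_k\phi\rangle=|\pi|^2-|D\phi|^2-\langle\phi,V'(\phi)\rangle .
\end{gathered}
\end{equation}
On $\partial\Omega$, the fields $\phi,\pi$ and the purely tangential components of $E,F,D\phi$ vanish. Therefore
\begin{equation}\label{eq:noflux}
p\cdot\nu=0,\qquad X_jT_{jk}\nu_k=0\quad\text{for $X$ tangent to }\partial\Omega .
\end{equation}
In an orthonormal frame $(\omega,e_1,e_2)$, the flux density $\mathfrak f=e+p\cdot\omega$ satisfies
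\[
2\mathfrak f=\sum_{a=1,2}\big(|E_a+F_{\omega a}|^2+|D_a\phi|^2\big)+|E_\omega|^2+|F_{12}|^2+|\pi+D_\omega\phi|^2+2V .
\]
Each component of $p_j+T_{jk}\omega_k$ is a quadratic form in the quantities squared here, plus a multiple of $V$. Hence
\begin{equation}\label{eq:dominant}
|p_j+T_{jk}\omega_k|+|\pi+D_\omega\phi|^2+|\phi|^6\lesssim\mathfrak f .
\end{equation}

Suppose that $0\in\overline\Omega$. For $t>0$ and $r\ge0$ let
\[
\cE_r(t)=\int_{\Omega\cap\{|x|<t+r\}}e(t,x)\,dx,\qquad\cE=\cE_0,\qquad\Omega(t)=\Omega\cap\{|x|<t\}.
\]
By \eqref{eq:cons} and \eqref{eq:noflux}, $\cE_r$ is nondecreasing. With $\omega=x/|x|$,
\[
\Phi:=\cE(t_2)-\cE(t_1)=\int_{\Omega(t_2)\setminus\Omega(t_1)}\mathfrak f(|x|,x)\,dx .
\]

\begin{lemma}\label{lem:Mor}
Let $\deg V=6$, and let $0<t_1<t_2$ with $t_2$ small, depending on the position of the origin in $\overline\Omega$. A regular solution on $[t_1,t_2]$ satisfies
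\[
\int_{\Omega(t_2)}V(\phi(t_2))\,dx\le C\Big(\frac{t_1}{t_2}+t_2+\Phi^{1/3}\Big),
\]
where $C$ depends on the solution only through its energy.
\end{lemma}

\begin{proof}
If $0\in\Omega$, the cone does not meet the boundary, and we let $X=x$. If $0\in\partial\Omega$, let $s$ be the signed distance to $\partial\Omega$ and $X=x+(s-x\cdot\nabla s)\nabla s$. Then $X$ is tangent to $\partial\Omega$, $X=x+O(|x|^2)$, and $\partial_kX_j=\delta_{jk}+O(|x|)$. Set
\[
J^0=te+X\cdot p+\langle\phi,\pi\rangle,\qquad J^k=tp_k+X_jT_{jk}+\langle\phi,D_k\phi\rangle .
\]
Since $e-T_{jj}=|D\phi|^2-|\pi|^2+4V$, we obtain for $|x|<t$ that
\[
\partial_tJ^0-\partial_kJ^k=4V-\langle\phi,V'(\phi)\rangle+O(te)\le C+Cte .
\]
We integrate over the truncated cone. By \eqref{eq:noflux}, $\partial\Omega$ contributes nothing. The slice $t=t_1$ contributes $O(t_1)$. On the mantle, \eqref{eq:dominant} gives $|J^0+\omega_kJ^k|\lesssim t_2\mathfrak f+\mathfrak f^{2/3}$. Thus
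\begin{equation}\label{eq:Mor1}
\int_{\Omega(t_2)}J^0\,dx\le C\big(t_1+t_2^2+t_2\Phi^{1/3}\big).
\end{equation}
For a lower bound we use $|x_jD_j\phi+\phi|\le t\,\big|D\phi+x|x|^{-2}\phi\big|$ and find
\[
J^0+Ct^2e\ge tV+\frac t2\Big(|D\phi|^2-\Big|D\phi+\frac{x\phi}{|x|^2}\Big|^2\Big)=tV-\frac t2\dv\Big(\frac{x|\phi|^2}{|x|^2}\Big).
\]
Extend $\phi$ by zero and let $v(x)=|\phi(|x|,x)|$. It follows that
\begin{equation}\label{eq:Mor2}
t_2\int_{\Omega(t_2)}V\,dx\le\int_{\Omega(t_2)}J^0\,dx+\frac12\int_{|x|=t_2}v^2+Ct_2^2 .
\end{equation}
By \eqref{eq:dominant}, $v^6+|\partial_rv|^2\lesssim\mathfrak f$. Integrating $\dv(xv^2)$ over $t_1<|x|<t_2$ gives
\[
t_2\int_{|x|=t_2}v^2\le t_1\int_{|x|=t_1}v^2+Ct_2^2\Phi^{1/3}.
\]
Integrating $\dv(x|\phi(t_1)|^2)$ over $|x|<t_1$ gives $\int_{|x|=t_1}v^2\lesssim t_1$. Together with \eqref{eq:Mor1} and \eqref{eq:Mor2}, this proves the lemma.
\end{proof}

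\begin{proof}[Proof of Proposition \ref{prop:nonconc}]
Fix $x_0\in\overline\Omega$. We translate $(T_*,x_0)$ to the origin and reverse time. Lemma \ref{lem:Mor} and the monotonicity of $\cE_r$ pass to admissible solutions. Letting $t_1\to0$ and then $t_2\to0$, we find $\int_{\Omega(t)}V\to0$ as $t\to0$. For $t<t_2$,
\[
\int_{\Omega\cap\{|x|<r\}}V(\phi(t))\le\int_{\Omega(t)}V+\cE_r(t)-\cE(t)\le\int_{\Omega(t)}V+\cE_r(t_2)-\cE(0+).
\]
This is as small as we wish if first $t_2$ and then $r$ are chosen small.

We return to the original coordinates. By compactness of $\overline\Omega$ and continuity of $\phi$ in $L^6$ on $[0,T_*)$, for every $\delta>0$ there is $r>0$ such that $\|\phi(t)\|_{L^6(K)}\le\delta$ for all $t<T_*$ and all cubes $K$ of side $r$. Let $f=(|\phi(t)|-L)_+$. We apply Sobolev's inequality on the cubes of a tiling, and then Kato's inequality:
\[
\|f\|_6^6\le\delta^4\sum_K\|f\|^2_{L^6(K)}\lesssim\delta^4\big(\|\nabla f\|_2^2+r^{-2}\|f\|_2^2\big)\lesssim\delta^4(1+r^{-2}L^{-4}).
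\]
It remains to let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

Let $s$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and let $s_0>0$ be small. Let $n$ be a smooth vector field on $\R^3$ which equals $\nabla s$ for $|s|<4s_0$. We write $\Omega_\ell=\{0<s<\ell\}$ and $\Sigma_\ell=\{|s|<\ell\}$.

\subsection{Scalar quasimodes}

Estimates of the type \eqref{eq:ball} and \eqref{eq:layer} below are known; see \cite{CT,So} and \cite{BHT,Tat}, respectively. We include proofs of the versions we need.

\begin{lemma}\label{lem:quasi}
Let $\lambda\ge1$. Let $v\in H^2(\Omega)$ satisfy the Dirichlet or Neumann condition and $\|v\|_2+\lambda^{-1}\|(\Delta+\lambda^2)v\|_2\le1$. For all balls $B_r$ and $0<\ell\le s_0$,
\begin{align}
\|v\|_{L^2(B_r\cap\Omega)}&\lesssim r^{1/2},&\|v\|_\infty&\lesssim\lambda,\label{eq:ball}\\
\|v\|_{L^2(\Omega_\ell)}&\lesssim\lambda^{1/3}\ell^{1/2},&\|\partial_nv\|_{L^2(\Omega_\ell)}&\lesssim\lambda\ell^{1/2}.\label{eq:layer}
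\end{align}
In the Dirichlet case we also have
\begin{equation}\label{eq:Dir}
\|v\|_{L^2(\Omega_\ell)}\lesssim\lambda\ell^{3/2},\qquad
\|vw\|_{L^2(\Omega_\ell)}\lesssim\lambda\ell^{1/2}\sup_{B_r}r^{-1/2}\|w\|_{L^2(B_r\cap\Omega)},
\end{equation}
where the second estimate requires $\ell\le1/\lambda$.
\end{lemma}

\begin{proof}
We may suppose that $v$ is real and $\lambda$ is large. Elliptic regularity gives $\|v\|_{H^k}\lesssim\lambda^k$ for $k\le2$.

\emph{Proof of \eqref{eq:ball}.} We localize with cutoffs whose normal derivative vanishes, pass to geodesic normal coordinates, and reflect oddly or evenly. This gives a compactly supported $v\in H^2(\R^3)$ with
\[
\partial_i(\gamma^{ij}\partial_jv)+\lambda^2v=f,\qquad\|f\|_2\lesssim\lambda,
\]
where $\gamma$ is Lipschitz and uniformly positive. After an affine change of variables, the ball is centered at $0$ and $\gamma^{ij}(0)=\delta^{ij}$. Let $a=(r^2+|x|^2)^{1/2}$ and $\mathcal Mv=\nabla a\cdot\nabla v+\frac12v\Delta a$. Since $\mathcal M$ is antisymmetric,
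\[
-\int f\,\mathcal Mv=\int\gamma^{ij}a_{ik}v_jv_k-\tfrac12a_k(\partial_k\gamma^{ij})v_iv_j+\tfrac12\gamma^{ij}(\Delta a)_i\,v\,v_j ,
\]
where subscripts denote derivatives. We have $|\nabla^ka|\lesssim a^{1-k}$ and $|\gamma^{ij}-\delta^{ij}|\lesssim|x|$. By Hardy's inequality, the left side and the errors from replacing $\gamma^{ij}$ by $\delta^{ij}$ are $O(\lambda^2)$. Hence
\[
\int a_{jk}v_jv_k-\tfrac14(\Delta^2a)v^2\lesssim\lambda^2 .
\]
As $\nabla^2a\ge r^2a^{-3}$ and $-\Delta^2a=15r^4a^{-7}$, we get
\[
\int_{B_{2r}}|\nabla v|^2+r^{-2}v^2\lesssim r\lambda^2 .
\]
This proves the ball estimate for $r\le1/\lambda$, and $r\to0$ gives the $L^\infty$-bound. For $r\ge1/\lambda$, we test the equation with $\zeta^2v$, where $\zeta$ is a cutoff to $B_{2r}$ which equals one on $B_r$. Then $\lambda^2\|\zeta v\|_2^2\lesssim\lambda\|\zeta v\|_2+r\lambda^2$, which suffices.

\emph{Proof of \eqref{eq:layer}.} We cut off $v$ to the collar, reflect, and regard it as a function of $s\in\R$ with values in $L^2(\partial\Omega)$. Then
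\[
v''+(\lambda^2-\mathcal A(|s|))v=f,\qquad\|f\|_{L^2}\lesssim\lambda,
\]
with a smooth family $\mathcal A(s)$ of self-adjoint second order elliptic operators on $\partial\Omega$. The function $\mathcal R=\|v'\|^2+\lambda^2\|v\|^2-\langle\mathcal Av,v\rangle$ satisfies $\mathcal R'=2\langle f,v'\rangle-\langle\mathcal A'v,v\rangle$, so $|\mathcal R|\lesssim\lambda^2$. Moreover,
\[
\tfrac12(\|v\|^2)''=2\|v'\|^2-\mathcal R+\langle f,v\rangle .
\]
Testing with a bump function of width $\ell$ gives $\int_{|s|<2\ell}\|v'\|^2\lesssim\ell^{-2}+\ell\lambda^2+\lambda$. This proves \eqref{eq:layer} for $\ell\ge h:=\lambda^{-2/3}$, since the first bound is then trivial.

For $\ell\le h$ we use that, uniformly in $k\in\R$,
\begin{equation}\label{eq:ODE}
\sup_{[-1,1]}|w^{(j)}|\lesssim\|w^{(j)}\|_{L^2(-2,2)}+\|w''+kw\|_{L^2(-2,2)},\qquad j=0,1 .
\end{equation}
Indeed, $z=w^{(j)}$ solves $z''+kz=F'$ with $\|F\|_2\lesssim\|w''+kw\|_2$. A bounded particular solution is the convolution of $F$ with $\frac12\sgn(s)\cos(\sqrt k\,s)$ if $k\ge0$, and with $\frac12\sgn(s)e^{-\sqrt{-k}|s|}$ if $k<0$. Homogeneous solutions satisfy $\sup_{[-1,1]}|z|\lesssim\|z\|_{L^2(-2,2)}$. This follows from convexity of $z^2$ for $k\le0$, from compactness for $0\le k\le10$, and from periodicity for $k\ge10$.

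Now $v''+(\lambda^2-\mathcal A(0))v$ has $L^2$-norm $O(\lambda+h\lambda^2)=O(h^{-2})$ on $|s|<2h$. We expand in eigenfunctions of $\mathcal A(0)$ and rescale \eqref{eq:ODE}. For $|s|\le h$ this yields
\[
\|v(s)\|^2\lesssim h^{-1}+h^3h^{-4}\lesssim\lambda^{2/3},\qquad
\|v'(s)\|^2\lesssim h^{-1}h\lambda^2+h\,h^{-4}\lesssim\lambda^2 ,
\]
and \eqref{eq:layer} follows.

\emph{Proof of \eqref{eq:Dir}.} The first bound follows from \eqref{eq:layer} and Poincar\'e's inequality in $s$. For the second, cover $\Omega_{1/\lambda}$ with bounded overlap by balls $B$ of radius $2/\lambda$ centered on $\partial\Omega$. Let $\zeta_B$ be a cutoff to $2B$ which equals one on $B$. Sobolev embedding, elliptic regularity, and Caccioppoli's inequality give
\[
\|\zeta_Bv\|_{C^{1/2}}\lesssim\|\Delta(\zeta_Bv)\|_2\lesssim\lambda^2\|v\|_{L^2(3B\cap\Omega)}+\|(\Delta+\lambda^2)v\|_{L^2(3B\cap\Omega)} .
\]
By the first bound, the squares of these quantities sum to $O(\lambda^3)$. Since $v$ vanishes on $\partial\Omega$,
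\[
\|vw\|^2_{L^2(\Omega_\ell)}\lesssim\sum_B\ell\,\|\zeta_Bv\|^2_{C^{1/2}}\|w\|^2_{L^2(B\cap\Omega)}\lesssim\ell\lambda^3\sup_B\|w\|^2_{L^2(B\cap\Omega)} .\qedhere
\]
\end{proof}

\subsection{Spectral clusters}

Choose a smooth $\kappa>0$ with $\partial_n\kappa=\kappa\dv n$ on $\partial\Omega$. For a vector field $u$ in the domain of $\cL$, set
\begin{equation}\label{eq:split}
u^D=u-(u\cdot n)n,\qquad u^N=\kappa\,u\cdot n,\qquad\text{so that }u=u^D+\kappa^{-1}u^Nn .
\end{equation}
Then $u^D=0$ on $\partial\Omega$. Since $n\cdot u^D=0$ nearby, also $\dv u^D=0$ on $\partial\Omega$. Therefore $\partial_nu^N=\kappa\dv u=0$ there. For scalars we let $u^D=u$ and $u^N=0$.

As in \cite{BS}, we reflect $u^D$ oddly and $u^N$ evenly in $s$. With a cutoff in $s<-s_0$, the last formula in \eqref{eq:split} then defines an extension $\tilde u\in H^2(\R^3)$.

If the $\Lambda$-spectrum of $u$ lies in $[1,2N]$, then $\|u\|_{H^k}\lesssim_kN^k\|u\|_2$ for all $k$. The Gagliardo--Nirenberg inequality with large $k$ gives, for $2\le q\le\infty$ and $\delta>0$,
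\begin{equation}\label{eq:Bern}
\|\nabla^ju\|_\infty\lesssim N^{j+3/2}\|u\|_2,\qquad\|\nabla^ju\|_\infty\lesssim_\delta N^{j+3/q+\delta}\|u\|_q .
\end{equation}

Let $1\le d\le|\tau|/2$. A \emph{cluster of type $(\tau,d)$} is a scalar or vector field with $\Lambda$-spectrum in $[|\tau|-d,|\tau|+d]$.

\begin{corollary}\label{cor:cluster}
Let $u$ be a cluster of type $(\tau,d)$ with $\|u\|_2=1$, and let $\lambda=2|\tau|$. Then $d^{-1/2}\tilde u$ satisfies \eqref{eq:ball} and \eqref{eq:layer}, with $B_r$ and $\Sigma_\ell$ in place of $B_r\cap\Omega$ and $\Omega_\ell$. Moreover, $d^{-1/2}u^D$ satisfies \eqref{eq:Dir}, and
\begin{equation}\label{eq:ext}
\|\nabla u\|_\infty\lesssim_\delta d^{1/2}|\tau|^{2+\delta},\qquad
\|(\Delta+\tau^2)\tilde u\|_{L^2(\Omega\cup\Sigma_\ell)}\lesssim|\tau|d+\tau^2\ell .
\end{equation}
\end{corollary}

\begin{proof}
Let $u_k$ be the part of $u$ with spectrum in $[k,k+1)$. The commutators of $\Delta$ with the coefficients in \eqref{eq:split} have order one. So the components of $u_k^D$ and $u_k^N$, divided by $C\|u_k\|_2$, satisfy the hypotheses of Lemma \ref{lem:quasi} at frequency $k$. Since $\sum_k\|u_k\|_2\lesssim d^{1/2}$, the first claims follow. The gradient bound follows from \eqref{eq:Bern} with $q=\infty$. Finally, $\|(\Delta+\tau^2)u\|_{L^2(\Omega)}\lesssim|\tau|d$, and the reflection $s\mapsto-s$ commutes with $\Delta$ up to $O(|s|)\nabla^2+O(1)\nabla$. This gives the last bound.
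\end{proof}

\subsection{Strichartz estimates}

Let $X_\pm^{k,b}=e^{\pm it\Lambda}\Lambda^{-k}H^b(\R;L^2)$. For $b\ge0$, splitting according to the sign of $\tau$ shows that $X^{k,b}=X_+^{k,b}+X_-^{k,b}$.

\begin{lemma}\label{lem:Str}
For $b>\frac12$, with norms taken over $\R\times\Omega$,
\[
\|u\|_{L^\infty_tH^1}+\|u\|_{L^4_tL^{12}_x}+\|u\|_{L^2_tL^{12}_x}+\|u\|_{L^\infty_xL^2_t}\lesssim\|u\|_{X^{1,b}} .
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{BSS} and Duhamel's formula, scalar waves with Dirichlet or Neumann condition satisfy
\[
\|v\|_{L^4([0,1];L^{12})}\lesssim\|v(0)\|_{H^1}+\|\partial_tv(0)\|_2+\|(\partial_t^2-\Delta)v\|_{L^1([0,1];L^2)} .
\]
We apply this to the components \eqref{eq:split} of $e^{\pm it\Lambda}f$ and obtain
\[
\|e^{\pm it\Lambda}f\|_{L^4([0,1];L^{12})}\lesssim\|\Lambda f\|_2 .
\]
This is a lossless form of one of the estimates in \cite{BS}. Elements of $X_\pm^{1,b}$ are integrable superpositions of the waves $e^{it\sigma}e^{\pm it\Lambda}f_\sigma$, and the $H^b$-norm is square summable over a smooth partition of $\R$ at unit scale. This proves the first three bounds.

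Let $\Pi_k$ be the spectral projection of $\Lambda$ onto $[k,k+1)$. By \eqref{eq:ball} and the Cauchy--Schwarz inequality,
\[
\|\hat u(\tau)\|_\infty\lesssim\sum_kk\|\Pi_k\hat u(\tau)\|_2\lesssim\big\|\Lambda(1+||\tau|-\Lambda|)^b\hat u(\tau)\big\|_2 .
\]
Plancherel's theorem at each fixed $x$ gives the last bound.
\end{proof}

\section{The null form estimate}\label{sec:null}

We begin with an algebraic remark. Integration by parts gives
\[
\cQ(u,v,w)+\cQ(u,w,v)=\int_{\partial\Omega}(u\cdot\nu)(v\cdot w).
\]
For scalars $v,w$, the right side vanishes. For three vector fields normal to the boundary, it is symmetric in $u,v,w$, so it cancels from the alternating sum. Consequently:
\begin{quote}
$(*)$ A null form can be written as a linear combination of terms $\cQ$ in which a prescribed argument never stands last. It can also be written so that a prescribed argument never stands in the middle.
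\end{quote}

\subsection{Three resonant clusters}

\begin{proposition}\label{prop:tri}
Let $\tau_1+\tau_2+\tau_3=0$, let $\mu=|\tau_1|=\min|\tau_i|$ be large, and let $\lambda=\max|\tau_i|$. Let $u_i$ be clusters of type $(\tau_i,d_i)$ with $\|u_i\|_2=1$ and $d_i\le\mu/2$. Set $\mathbf d=(d_1d_2d_3)^{1/2}$. Then each of $\cQ(u_1,u_2,u_3)$ and $\cQ(u_2,u_1,u_3)$, when defined, is bounded by
\begin{equation}\label{eq:tri}
C\lambda\big(\mu^{29/60}\,\mathbf d+d_{\max}d_{\min}^{1/2}\log\mu\big).
\end{equation}
\end{proposition}

What matters is that $\frac{29}{60}<\frac12$. H\"older's inequality and \eqref{eq:ball} only give the exponent $1$.

\begin{proof}
Note that $|\tau_2|\sim|\tau_3|\sim\lambda$. We choose
\[
\rho_0=\mu^{31/120},\qquad\ell=\mu^{-31/30},
\]
so that
\begin{equation}\label{eq:param}
\mu\rho_0^{-2}=\mu\ell^{1/2}=\mu^{29/60},\qquad\mu^{1/3}\Big(\frac{\rho_0}{\mu\ell}\Big)^{1/2}=\mu^{29/60-1/240}.
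\end{equation}
Let $\vartheta$ be a smooth function of $s$ with $\vartheta=0$ for $s\le\ell/2$, $\vartheta=1$ for $s\ge\ell$, and $|\vartheta'|\lesssim1/\ell$. We split the integral defining $\cQ$ with $1-\vartheta$ and $\vartheta$.

\emph{Step 1: the boundary layer.} In $\Omega_\ell$ we have $|u\cdot\nabla v|\le|u||\partial_nv|+|u^D||\nabla v|$. In the next two displays, the $L^2$-norms are taken over $\Omega_\ell$. By Corollary \ref{cor:cluster}, the contribution to $\cQ(u_1,u_2,u_3)$ is at most
\[
\|u_1\|_\infty\|\partial_nu_2\|_2\|u_3\|_2+\big\||u_1^D||u_3|\big\|_2\|\nabla u_2\|_2\lesssim\lambda\mu\ell^{1/2}\mathbf d .
\]
The contribution to $\cQ(u_2,u_1,u_3)$ is at most
\[
\big(\|u_2\|_\infty\|\partial_nu_1\|_2+\|u_2^D\|_2\|\nabla u_1\|_\infty\big)\|u_3\|_2\lesssim\lambda\big(\mu\ell^{1/2}+\mu^{2+1/30}\ell^{3/2}\big)\mathbf d .
\]
Both are acceptable by \eqref{eq:param}.

\emph{Step 2: an almost harmonic function.} Let $f_i$ be a Cartesian component of $\tilde u_i$, and let $r_i=(\Delta+\tau_i^2)f_i$. For $|y|\le\rho_0$ set
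\[
x_1=x+\frac y{\tau_1},\quad x_2=x-\frac y{\tau_2},\quad x_3=x,\qquad
H(y)=\int_\Omega\vartheta(x)\prod_{i=1}^3f_i(x_i)\,dx .
\]
Since $f_i\in H^2(\R^3)$, the function $H$ is $C^2$, and
\[
\partial_jH(0)=\int_\Omega\vartheta\Big(\frac{\partial_jf_1}{\tau_1}f_2-f_1\frac{\partial_jf_2}{\tau_2}\Big)f_3\,dx .
\]
Suppose that $\dv u_1=0$. If $f_1$ is the $j$-th component of $u_1$ and we sum over $j$, the first term drops out. If instead $\dv u_2=0$, the second term drops out in the same way. So the remaining part of either form is a finite sum of terms $-\tau_2\partial_jH(0)$ or $\tau_1\partial_jH(0)$. It suffices to bound $|\nabla H(0)|$ by a multiple of the bracket in \eqref{eq:tri}.

Let $\Pi(x,y)=f_1(x_1)f_2(x_2)$. In $\tau_1\tau_2\Delta_y\Pi+\Delta_x\Pi$, the terms $\nabla f_1\cdot\nabla f_2$ cancel. Using $\tau_1+\tau_2=-\tau_3$, we find
\[
\tau_1\tau_2\Delta_y\Pi+(\Delta_x+\tau_3^2)\Pi=-\tau_3\Big(\frac{r_1(x_1)}{\tau_1}f_2(x_2)+f_1(x_1)\frac{r_2(x_2)}{\tau_2}\Big).
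\]
We multiply by $\vartheta f_3$ and integrate by parts in $x$. This gives $\Delta H=I_1+I_2+I_3+I_\partial$, where
\begin{equation}\label{eq:harm}
\begin{aligned}
I_i&=-\frac{\tau_3}{\tau_1\tau_2}\int_\Omega\vartheta\,\frac{r_i(x_i)}{\tau_i}\prod_{j\ne i}f_j(x_j)\,dx,\\
I_\partial&=\frac1{\tau_1\tau_2}\int_\Omega\nabla\vartheta\cdot(f_3\nabla_x\Pi-\Pi\nabla f_3)\,dx .
\end{aligned}
\end{equation}
Let $\Av_\rho$ denote the average over $|y|<\rho$. Testing $\Delta H$ with a truncation of $\nabla|y|^{-1}$ yields
\[
|\nabla H(0)|\lesssim\rho_0^{-1}\Av_{\rho_0}|H|+\int_{|y|<\rho_0}\frac{|\Delta H(y)|}{|y|^2}\,dy .
\]
By \eqref{eq:ext}, on the set of points $x_i$ which occur,
\begin{equation}\label{eq:ri}
\|r_i/\tau_i\|_{L^2}\lesssim d_i+\rho_0 .
\end{equation}
Together with $\|f_1\|_{W^{2,\infty}}\lesssim\mu^4$, \eqref{eq:harm} gives the crude bound $|\Delta H|\lesssim\mu^6$, uniformly in $\lambda$. Therefore
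\begin{equation}\label{eq:grad}
|\nabla H(0)|\lesssim1+\rho_0^{-1}\Av_{\rho_0}|H|+\log\mu\,\sup_{\rho\le\rho_0}\rho\Av_\rho|\Delta H| .
\end{equation}

\emph{Step 3: the interior terms.} Fix $\rho\le\rho_0$ and let $r=\rho/\mu$. Let $O\subseteq\Omega$ and $F_i\ge0$. We tile $\R^3$ by cubes $K$ of side $r$. The Cauchy--Schwarz inequality in $(x,y)$ on each cube gives
\begin{equation}\label{eq:avg}
\Av_\rho\int_O\prod_iF_i(x_i)\,dx\lesssim r^{-3/2}\sum_{K\cap O\ne\emptyset}\|F_1\|_{L^2(3K)}\,m_K\,\|F_3\|_{L^2(K\cap O)},
\end{equation}
where
\[
m_K^2=\Av_\rho\int_{K\cap O}F_2(x_2)^2\,dx\le\|F_2\|^2_{L^2(3K)} .
\]
We always put one factor with $F_j=|f_j|$ in $\ell^\infty_K$, where it is $O((rd_j)^{1/2})$ by Corollary \ref{cor:cluster}, and the other two in $\ell^2_K$. With $O=\Omega$ and \eqref{eq:ri} we obtain
\[
\rho_0^{-1}\Av_{\rho_0}|H|\lesssim\mu\rho_0^{-2}\mathbf d,\qquad
\rho\Av_\rho|I_i|\lesssim(d_i+\rho_0)\min_{j\ne i}d_j^{1/2}\le d_{\max}d_{\min}^{1/2}+\rho_0\mathbf d .
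\]
These contributions to \eqref{eq:grad} are acceptable.

\emph{Step 4: the term $I_\partial$.} Here $O=\Omega_\ell$, and only derivatives in the direction $n(x)$ occur. For $i=1,2$ we have $|n(x)\cdot\nabla f_i(x_i)|\lesssim G_i(x_i)$, where
\[
G_i=|\partial_nf_i|+\frac\rho{|\tau_i|}|\nabla f_i| .
\]
The second summand has $L^2$-norm $O(\rho)$, and $\rho\le|\tau_i|$. So Corollary \ref{cor:cluster} gives
\begin{equation}\label{eq:G}
\|G_i\|_{L^2(\Sigma_h)}\lesssim|\tau_i|(d_ih)^{1/2}\qquad\text{for }\rho/|\tau_i|\le h\le s_0 .
\end{equation}
The cubes $3K$ in \eqref{eq:avg} now lie in $\Sigma_{h_1}$, where $h_1=C\rho_0/\mu$. We apply \eqref{eq:avg} to three triples $(F_1,F_2,F_3)$.

For $(|f_1|,|f_2|,|\partial_nf_3|)$, we put $F_2$ in $\ell^\infty$. By \eqref{eq:layer}, the product of the two $\ell^2$-norms is at most $C\mu^{1/3}(d_1h_1)^{1/2}\,\lambda(d_3\ell)^{1/2}$.

For $(G_1,|f_2|,|f_3|)$, we again put $F_2$ in $\ell^\infty$. The product of the $\ell^2$-norms is at most $C\mu(d_1h_1)^{1/2}\,\lambda^{1/3}(d_3\ell)^{1/2}$, which is no larger than the previous bound.

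For $(|f_1|,G_2,|f_3|)$, we put $F_3$ in $\ell^\infty$. Let $h_2=\ell+\rho/|\tau_2|$. The layer $\Omega_\ell$ fills a fraction $O(\ell/h_2)$ of any ball of radius $\rho/|\tau_2|$. By Fubini's theorem and \eqref{eq:G},
\[
\sum_Km_K^2\lesssim\frac\ell{h_2}\|G_2\|^2_{L^2(\Sigma_{h_2})}\lesssim\lambda^2d_2\ell .
\]

In all three cases, \eqref{eq:avg} is at most $Cr^{-1}\mu^{1/3}\lambda(h_1\ell)^{1/2}\mathbf d$. Hence
\[
\rho\Av_\rho|I_\partial|\lesssim\frac\rho{\mu\lambda\ell}\,r^{-1}\mu^{1/3}\lambda(h_1\ell)^{1/2}\mathbf d\lesssim\mu^{1/3}\Big(\frac{\rho_0}{\mu\ell}\Big)^{1/2}\mathbf d .
\]
By \eqref{eq:param}, this leaves room for the logarithm in \eqref{eq:grad}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:null}}

The passage from clusters to $X^{k,b}$ is in the spirit of Burq--G\'erard--Tzvetkov \cite{BGT}. Let $u_i$ have $\Lambda$-spectrum in $[N_i,2N_i)$ with $N_i$ dyadic. By symmetry we may suppose that $N_1\le N_2$. We normalize
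\[
\|u_1\|_{X^{0,b}}=\|u_2\|_{X^{0,b}}=\|u_3\|_{X^{0,b'}}=1,
\]
and now let $\mu=\min N_i$ and $\lambda=\max N_i$. We call the triple \emph{balanced} if the two largest $N_i$ differ by a factor of at most $4$. We claim that
\begin{equation}\label{eq:dyadic}
\Big|\int\cT(u_1,u_2,u_3)\,dt\Big|\lesssim N_1N_2
\begin{cases}\mu^{-\eta/2}&\text{in the balanced case,}\\ \lambda^{-\eta}&\text{otherwise.}\end{cases}
\end{equation}
The theorem follows by summation, with the Cauchy--Schwarz inequality in the two largest frequencies.

We split $u_1,u_2$ according to whether the modulation $||\tau|-\Lambda|$ exceeds $d_*$, and $u_3$ according to whether it exceeds $d_*'$. Here $(d_*,d_*')=(\mu/8,\mu^{9/10})$ in the balanced case, and $d_*=d_*'=\lambda/16$ otherwise. By $(*)$,
\[
|\cT(u_1,u_2,u_3)|\lesssim\int_\Omega\big(|u_1||\nabla u_2|+|\nabla u_1||u_2|\big)|u_3|\,dx .
\]

\emph{High modulation of $u_1$ or $u_2$.} We put this factor and $u_3$ in $L^2_t$, and the remaining factor in $L^\infty_t$. We apply \eqref{eq:Bern} to the factor of lowest frequency. The resulting bound is
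\[
N_2\mu^{3/2}d_*^{-b}\le N_1N_2\,\mu^{1/2}d_*^{-b},
\]
which is acceptable.

\emph{High modulation of $u_3$.} The same argument gives $N_2\mu^{3/2}(d_*')^{-b'}$. On the other hand, Lemma \ref{lem:Str} and \eqref{eq:Bern} give
\[
\|u_1\|_{L^2L^\infty}+N_1^{-1}\|\nabla u_1\|_{L^2L^\infty}\lesssim N_1^{4/3},
\]
and thus the bound $N_2N_1^{4/3}(d_*')^{-b'}$. Since $\min(N_1^{4/3},\mu^{3/2})\le N_1\mu^{3/8}$ and $\frac9{10}b'>\frac38+\eta$, this is acceptable.

\emph{Low modulations.} In the unbalanced case, the time frequencies cannot add up to zero, so the integral vanishes. In the balanced case we have $\lambda\sim N_2$. By \eqref{eq:Bern} we may suppose that $\mu$ is large.

We decompose dyadically in the modulations, with $1\le d_1,d_2\le\mu/8$ and $1\le d_3\le2\mu^{9/10}$. Then $\hat u_i(\tau_i)$ is a cluster of type $(\tau_i,d_i)$, and $|\tau_i|\sim N_i$. By Plancherel's theorem, we have to integrate $\cT(\hat u_1(\tau_1),\hat u_2(\tau_2),\hat u_3(\tau_3))$ over the plane $\tau_1+\tau_2+\tau_3=0$. By $(*)$, the factor with the smallest $|\tau_i|$ need not stand last, so Proposition \ref{prop:tri} applies. One of the $\tau_i$ ranges over a set of measure $O(\mu)$. Young's inequality gives the bound
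\[
\lambda\mu^{1/2}\big(\mu^{29/60}\mathbf d+d_{\max}d_{\min}^{1/2}\log\mu\big)\,d_1^{-b}d_2^{-b}d_3^{-b'} .
\]
The first term is at most $C\lambda\mu^{59/60+2\eta}\le C\lambda\mu^{1-\eta}$. If $d_{\max}$ is $d_1$ or $d_2$, the second is at most $\lambda\mu^{1/2}d_{\max}^{1-b}\log\mu$. Otherwise it is at most $\lambda\mu^{1/2}d_3^{1-b'}\log\mu$. Both are $O(\lambda\mu^{1-\eta}\log\mu)$. There are $O(\log^3\mu)$ triples $(d_i)$, and $\lambda\mu\lesssim N_1N_2$. This proves \eqref{eq:dyadic}. \qed

\section{Local estimates in the energy space}\label{sec:local}

We prove Proposition \ref{prop:local}. Its hypotheses are strict inequalities, so it suffices to consider regular solutions.

\subsection{A Coulomb gauge with a mass term}

Let $Y=L^\infty\cap W^{1,3}(\Omega)$. Its elements are multipliers on $L^2$ and $H^1$. We have
\begin{equation}\label{eq:Y}
\|\Delta_D^{-1}(fh)\|_Y\lesssim\|f\|_{H^1}\|h\|_2 .
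\end{equation}
Indeed, the $W^{1,3}$-bound follows from $fh\in L^{3/2}$. The $L^\infty$-bound follows from Hardy's inequality, because the Green function is at most $(4\pi|x-y|)^{-1}$.

For $g=e^\chi$ we have $(\partial g)g^{-1}=\Theta(\chi)\partial\chi$, where $\Theta(\chi)=\int_0^1\operatorname{Ad}(e^{\theta\chi})\,d\theta$.

\begin{lemma}\label{lem:gauge}
Let $R\ge1$, and let $M$ be large depending on $R$. There is a smooth Lipschitz map $A\mapsto\chi\in H^2\cap H^1_0(\Omega;\g)$ on the ball $\|A\|_{H^1}<2R$ such that $g=e^\chi$ satisfies
\begin{equation}\label{eq:gauge}
\dv A^g=-M\chi,\qquad\|\chi\|_{H^2}+M^{1/8}\|\chi\|_Y\le C\|A\|_{H^1}.
\end{equation}
The constant $C$ does not depend on $R$ or $M$.
\end{lemma}

\begin{proof}
The equation is equivalent to
\[
\chi=(M-\Delta_D)^{-1}\dv\big((\Theta(\chi)-1)\nabla\chi-e^\chi Ae^{-\chi}\big).
\]
Let $\|\chi\|_M=\|\chi\|_{H^2}+M\|\chi\|_2$. The resolvent is bounded from $L^2$ to this norm, uniformly in $M\ge1$. By interpolation, $\|\chi\|_Y\lesssim\|\chi\|_{H^{7/4}}\lesssim M^{-1/8}\|\chi\|_M$. On the ball $\|\chi\|_M\le2CR$, the expression under the divergence is therefore Lipschitz in $\chi$, with values in $H^1$ and constant $O(RM^{-1/8})$. At $\chi=0$ it equals $-A$. The claim follows from the contraction principle with a parameter.
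\end{proof}

Let $U$ be a regular solution on $I=[0,T']$, $T'\le T\le1$, with $\sup_I\|U\|_{\cH^1}\le R$. We apply Lemma \ref{lem:gauge} at each time. Since $A\in C^1(I;H^1)$, we have $\chi\in C^1(I;H^2)$. Let $A_0=-(\partial_tg)g^{-1}=-\Theta(\chi)\partial_t\chi$, which vanishes on $\partial\Omega$. By gauge covariance, \eqref{eq:ZP} becomes
\begin{equation}\label{eq:gauged}
\partial_tZ^g=P^g+(\nabla A_0,0)-A_0Z^g,\qquad\partial_tP^g=-\cL\PP Z^g+\cN(Z^g)-A_0P^g .
\end{equation}
These identities hold in $L^2$. Indeed, $\nabla g=gA-A^gg$ gives
\[
\Delta g=(\partial_jg)A_j+g\dv A+M\chi g-A^g_j\partial_jg .
\]
This bounds $g$ successively in $W^{2,3}$, $W^{2,6}$, and $H^3$. Thus $Z^g\in L^\infty(I;H^2)$. We use this fact only qualitatively.

Below, $C_R$ denotes constants which depend on $R$ and $M=M(R)$. We call a quantity \emph{controlled} in a space if, at each time, its norm is at most $C_R$, and its difference for two such solutions is at most $C_R\|U(t)-U'(t)\|_{\cH^1}$. Thus $\chi$ and $g$ are controlled in $H^2$, and $U^g$ in $H^1\times L^2$. We decompose
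\begin{equation}\label{eq:decomp}
Z^g=z+(q,0),\qquad P^g=\PP P^g+(\nabla\omega,0),
\end{equation}
where
\[
z=\PP Z^g,\qquad q=-M\nabla\Delta_D^{-1}\chi,\qquad\omega=-\Delta_D^{-1}\varrho(U^g).
\]
Then $q$ is controlled in $H^3$, and $\omega$ is controlled in $Y$ by \eqref{eq:Y}.

The divergence of the first equation in \eqref{eq:gauged} gives
\[
-\Delta A_0+M\Theta(\chi)^{-1}A_0-\dv[A^g,A_0]=\dv E^g .
\]
For large $M$, the matrix $\Theta(\chi)$ is uniformly close to the identity, and $\|A^g\|_6$ has a bound independent of $M$. Moreover,
\[
\Big|\int\langle[A^g,A_0],\nabla A_0\rangle\Big|\lesssim\|A^g\|_6\|A_0\|_2^{1/2}\|\nabla A_0\|_2^{3/2}.
\]
We fix $M$ so large that the operator on the left is coercive on $H^1_0$. Then $A_0$ is controlled in $H^1$. By the Gauss law and \eqref{eq:gauge},
\begin{equation}\label{eq:A0}
\Delta A_0=[A^g_j,E^g_j-\partial_jA_0]+\phi^g\diamond\pi^g+M\Theta(\chi)^{-1}A_0+M[\chi,A_0] .
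\end{equation}
So $A_0$ is controlled in $Y$ by \eqref{eq:Y}.

\subsection{The wave part}

For $z=(a,\varphi)$ with $\dv a=0$, define a symmetric bilinear map $\cB$ by
\[
\cB(z,z)=\PP\big(2[a_k,\partial_ka_j]-[a_k,\partial_ja_k]-\varphi\diamond\partial_j\varphi,\ 2a_k\partial_k\varphi\big).
\]
These are the terms of $\PP\cN(z)$ which contain a derivative. Since $[a_j,a_k]=0$ and $\varphi=0$ on $\partial\Omega$, integration by parts shows that $-\cB(z,z)$ is the gradient, on the range of $\PP$, of the cubic form
\[
\int_\Omega\langle\partial_ja_k,[a_j,a_k]\rangle+\langle\partial_j\varphi,a_j\varphi\rangle\,dx .
\]
In an orthonormal basis, the structure constants of $\g$ are totally antisymmetric. Hence the polarization of this cubic form is a linear combination of null forms, and Theorem \ref{thm:null} gives
\begin{equation}\label{eq:B}
\|\cB(z_1,z_2)\|_{X_+^{0,-b'}}\lesssim\|z_1\|_{X^{1,b}}\|z_2\|_{X^{1,b}} .
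\end{equation}

Let $\psi=\Lambda z-i\PP P^g$, so that $z=\Lambda^{-1}\operatorname{Re}\psi$. We apply $\PP$ to \eqref{eq:gauged} and use $\PP\nabla A_0=0$. This gives
\begin{equation}\label{eq:psi}
\partial_t\psi=i\Lambda\psi-i\cB(z,z)+f,\qquad f=i\big(0,V'(\phi^g)\big)+f_0 ,
\end{equation}
where $f_0$ is controlled in $L^2$. Indeed, $f_0$ consists of $\Lambda\PP(A_0Z^g)$, $\PP(A_0P^g)$, $z$, the cubic terms, and the quadratic terms which contain $q$.

Write $\psi=\psi_0+\psi_1$ with $\psi_1=-i\int_0^te^{i(t-t')\Lambda}\cB(z,z)\,dt'$, and set
\[
\alpha=\|\psi(0)\|_2+\|f\|_{L^1(I;L^2)},\qquad\beta=\|e^{-it\Lambda}\psi_1\|_{\dot H^b(I;L^2)} .
\]
Here $\dot H^b$ refers to the Gagliardo seminorm. Since $\psi_1(0)=0$ and $\frac12<b<1$, the number $\beta$ is comparable to the restriction norm of $\psi_1$ in $X^{0,b}_+$, uniformly in $T'\le1$. Since $\cB(z,z)\in L^\infty(I;L^2)$, it is a continuous function of $T'$ which tends to zero with $T'$.

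The function $\psi_0$ is a superposition of the waves $1_{t\ge t'}e^{it\Lambda}h$, $\|h\|_2=1$, with total mass at most $\alpha$. Lemma \ref{lem:Str} and Minkowski's inequality give, on $I$,
\begin{equation}\label{eq:zbounds}
\|\psi\|_{L^\infty L^2}+\|z\|_{L^4L^{12}}+\|z\|_{L^5L^{10}}+\|z\|_{L^\infty_xL^2_t}\lesssim\alpha+\beta .
\end{equation}
The cutoffs $1_{t\ge t'}$ can be pulled out of $\cB$. They are uniformly bounded on $X_+^{0,-b'}$, because $b'<\frac12$. So \eqref{eq:B} implies $\|1_I\cB(z,z)\|_{X_+^{0,-b'}}\lesssim(\alpha+\beta)^2$. We also use the standard estimate
\[
\Big\|\int_0^tF\,dt'\Big\|_{H^b(0,T)}\lesssim T^{1-b-b'}\|F\|_{H^{-b'}(\R)}\qquad\big(0\le b'<\tfrac12<b\le1-b',\ T\le1\big)
\]
for the restriction norm (see \cite[Lemma 2.1]{GTV}). We obtain
\begin{equation}\label{eq:beta}
\beta\lesssim T^\eta(\alpha+\beta)^2 .
\end{equation}

\subsection{The remaining components}

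We claim that, for $t\in I$,
\begin{equation}\label{eq:rest}
\begin{split}
&\|g(t)-g(0)\|_{H^2}+\|q(t)-q(0)\|_{H^1}+\|\nabla(\omega(t)-\omega(0))\|_2\\
&\qquad\le C_RT^{1/2}\big(1+\|z\|_{L^\infty_xL^2_t}\big).
\end{split}
\end{equation}
For $q$ this holds because $\partial_tq=M\nabla\Delta_D^{-1}(\Theta(\chi)^{-1}A_0)$ is controlled in $H^1$.

For $\omega$, note that $F_*=\partial_tE^g+\curl\curl A^g$ is controlled in $L^{3/2}$ by \eqref{eq:gauged}, and that $\partial_t\Delta\omega=\dv F_*$. As $\omega$ is controlled in $W^{1,3}_0$,
\[
\|\nabla(\omega(t)-\omega(0))\|_2^2=\int_0^t\!\int_\Omega\big\langle F_*(t'),\nabla(\omega(t)-\omega(0))\big\rangle\,dx\,dt'\le C_RT .
\]

For $g$ we use
\[
\partial_t\Delta g=-(\Delta A_0)g-2\nabla A_0\cdot\nabla g-A_0\Delta g .
\]
By \eqref{eq:A0}, the right side is a sum of terms $h$ and $zh$ with $h$ controlled in $L^2$. Moreover,
\[
\Big\|\int_0^t|z||h|\,dt'\Big\|_2\le\|z\|_{L^\infty_xL^2_t}\|h\|_{L^2(I\times\Omega)}\le C_RT^{1/2}\|z\|_{L^\infty_xL^2_t}.
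\]
Since $g(t)-g(0)$ vanishes on $\partial\Omega$, elliptic regularity completes the proof of \eqref{eq:rest}.

\subsection{Conclusion of the proof of Proposition \ref{prop:local}}

Let $C_0$ denote constants which depend on $R_0$, but not on $R$ or $M$.

\emph{Proof of (i).} We make the bootstrap assumption $\sup_I\|U\|_{\cH^1}\le R$. By \eqref{eq:gauge}, we have $\|g(0)\|_{H^2}+\|U^g(0)\|_{\cH^1}\le C_0$. If $\cS_U(I)<1$, then $\|V'(\phi^g)\|_{L^1L^2}\lesssim1$. If $\deg V\le4$, then $V'(\phi^g)$ is controlled in $L^2$. In both cases, $\alpha\le C_0+C_RT$.

If $T$ is small depending on $R$, then \eqref{eq:beta} and continuity in $T'$ give $\beta\le1$. By \eqref{eq:decomp}, \eqref{eq:zbounds}, and \eqref{eq:rest}, it follows that $\|g(t)\|_{H^2}+\|U^g(t)\|_{\cH^1}\le C_0$ on $I$. Undoing the gauge transformation, we obtain
\[
\sup_I\|U\|_{\cH^1}+\|\phi\|_{L^4(I;L^{12})}\le C_0 .
\]
We choose $R=2\max(C_0,R_0,1)$, then $M$, and then $T$. This closes the bootstrap.

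\emph{Proof of (ii).} Let $\epsilon\le1$, so that the bounds above hold for both solutions. Denote differences by $\delta$, and let $\mathcal D=\sup_I\|\delta U\|_{\cH^1}$. Let $\alpha_\delta,\beta_\delta$ be the quantities $\alpha,\beta$ formed with $\delta\psi(0)$, $\delta f$, and $\delta\psi_1$. Since $|V''(\phi)|\lesssim1+|\phi|^4$, the arguments for \eqref{eq:zbounds} and \eqref{eq:beta} give
\[
\alpha_\delta\le C_R\|\delta U(0)\|_{\cH^1}+C_RT\mathcal D+C\epsilon^4(\alpha_\delta+\beta_\delta),\qquad\beta_\delta\le C_0T^\eta(\alpha_\delta+\beta_\delta).
\]
The proof of \eqref{eq:rest} applies to $\delta g,\delta q,\delta\omega$, with right side $C_RT^{1/2}(\mathcal D+\alpha_\delta+\beta_\delta)$. Therefore
\[
\mathcal D\le C_R\big(\|\delta U(0)\|_{\cH^1}+\alpha_\delta+\beta_\delta+T^{1/2}\mathcal D\big).
\]
For small $\epsilon$ and $T$, we conclude that $\mathcal D+\alpha_\delta+\beta_\delta\le C_R\|\delta U(0)\|_{\cH^1}$. Finally, $\phi=g^{-1}\phi^g$ gives $\|\delta\phi\|_{L^5L^{10}}\le C_R(\mathcal D+\alpha_\delta+\beta_\delta)$. This proves Proposition \ref{prop:local}, and with it Theorem \ref{thm:main}. \qed

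\appendix

\section{Local well-posedness at high regularity}\label{app}

\begin{proposition}\label{prop:reg}
Every $U_0\in\cH^2$ gives rise to a unique maximal regular solution on some interval $[0,T_*)$. It is $C^1$ in time with values in $H^1\times L^2$, and it conserves energy. If $T_*<\infty$, then $\|U\|_{\cH^1}+\|\partial_tU\|_{\cH^1}$ is unbounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
Following Eardley--Moncrief \cite{EM}, we insert the Gauss law into the equation for $\PP^\perp A$. In the unknowns $z=\PP Z$, $q=\PP^\perp Z$, and $w=\PP^\perp P$, a regular solution satisfies
\begin{equation}\label{eq:mod}
\partial_t^2z+\cL z=\PP\cN(Z),\qquad\partial_tq=\big(-\nabla\Delta_D^{-1}\varrho(U),0\big),\qquad\partial_tw=\PP^\perp\cN(Z),
\end{equation}
where $Z=z+q$ and $P=\partial_tz+w$.

\emph{Existence and uniqueness.} Let $T\le1$ and $F\in C^1([0,T];L^2)$, and let the data lie in $D(\cL)\times D(\Lambda)$. Integration by parts in Duhamel's formula shows that the solution of $\partial_t^2z+\cL z=F$ satisfies
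\[
\|z\|_{CH^2}+\|\partial_tz\|_{CH^1}\lesssim\|z(0)\|_{H^2}+\|\partial_tz(0)\|_{H^1}+\|F(0)\|_2+\|\partial_tF\|_{L^1L^2}.
\]
No boundary condition on $F$ is required. On bounded subsets of $H^2\times H^1$, the maps $\cN$ and $\varrho$ are Lipschitz into $H^1$, and the derivative $\cN'(Z)$ is Lipschitz into the bounded operators $H^1\to L^2$. Also, the range of $\nabla\Delta_D^{-1}$ satisfies \eqref{eq:BC}. We use the norm
\[
\|(z,q)\|_{CH^2}+\|(\partial_tz,w)\|_{CH^1}+T^{1/2}\|\partial_tq\|_{CH^1}
\]
on functions with the given initial values. The iteration for \eqref{eq:mod} preserves a large ball and has Lipschitz constant $O(T^{1/2})$ on it. So \eqref{eq:mod} has a unique solution, for a time which depends only on $\|U_0\|_{\cH^2}$.

\emph{The Gauss law.} Let $\Gamma=\dv E+\varrho(U)$. By \eqref{eq:mod}, we have $\partial_tA=E-\nabla\Delta_D^{-1}\Gamma$, and the other three evolution equations in \eqref{eq:YMH} hold. Using $D_jD_kF_{kj}=0$, $\psi\diamond\psi=0$, and $\phi\diamond V'(\phi)=0$, we compute
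\[
\partial_t\Gamma=-[\partial_j\Delta_D^{-1}\Gamma,E_j].
\]
Hence $\|\partial_t\Gamma\|_2\lesssim\|E\|_3\|\Gamma\|_2$, and $\Gamma=0$ by Gr\"onwall's inequality. Conservation of energy follows from \eqref{eq:cons} and \eqref{eq:noflux}.

\emph{Continuation.} Suppose that $T_*<\infty$, and that $U$ and $\partial_tU$ are bounded in $H^1\times L^2$. Then $P$ is bounded in $H^1$, and $\phi(t)$ converges in $H^1$ as $t\to T_*$. So $\|(|\phi|-L)_+\|_6\to0$ as $L\to\infty$, uniformly in $t$. We have $\|Z\|_\infty^2\lesssim\|Z\|_{H^1}\|Z\|_{H^2}$ and
\[
\big\||\phi|^5\big\|_2\lesssim L^5+\|(|\phi|-L)_+\|_6^3\,\|\phi\|_\infty^2 .
\]
Thus $\|\cN(Z)\|_2\le C_\delta+\delta\|Z\|_{H^2}$ for every $\delta>0$. The first two equations in \eqref{eq:mod} now give
\[
\|z(t)\|_{H^2}\le C_\delta+C\delta\|Z(t)\|_{H^2},\qquad\|q(t)\|_{H^2}\le C+C\int_0^t\|Z\|_{H^2}\,dt' .
\]
By Gr\"onwall's inequality, $U$ is bounded in $\cH^2$. It therefore extends beyond $T_*$, which is a contradiction.
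\end{proof}

\begin{thebibliography}{99}

\bibitem{BHT} A. Barnett, A. Hassell, and M. Tacy. Comparable upper and lower bounds for boundary values of Neumann eigenfunctions and tight inclusion of eigenvalues. \emph{Duke Math. J.} 167 (2018).

\bibitem{BSS} M. D. Blair, H. F. Smith, and C. D. Sogge. Strichartz estimates for the wave equation on manifolds with boundary. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{BGT} N. Burq, P. G\'erard, and N. Tzvetkov. Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces. \emph{Invent. Math.} 159 (2005).

\bibitem{BLP} N. Burq, G. Lebeau, and F. Planchon. Global existence for energy critical waves in 3-D domains. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{BP} N. Burq and F. Planchon. Global existence for energy critical waves in 3-D domains: Neumann boundary conditions. \emph{Amer. J. Math.} 131 (2009).

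\bibitem{BS} N. Burq and R. Schippa. Strichartz estimates for Maxwell equations on domains with perfectly conducting boundary conditions. arXiv:2304.13368.

\bibitem{CT} H. Christianson and J. A. Toth. Non-concentration estimates for Laplace eigenfunctions on compact $C^\infty$ manifolds with boundary. arXiv:2412.17935.

\bibitem{CS} P. T. Chru\'sciel and J. Shatah. Global existence of solutions of the Yang--Mills equations on globally hyperbolic four dimensional Lorentzian manifolds. \emph{Asian J. Math.} 1 (1997).

\bibitem{EM} D. M. Eardley and V. Moncrief. The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I and II. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, and G. Velo. On the Cauchy problem for the Zakharov system. \emph{J. Funct. Anal.} 151 (1997).

\bibitem{Gr} M. G. Grillakis. Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity. \emph{Ann. of Math.} 132 (1990).

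\bibitem{Iv} O. Ivanovici. Counterexamples to the Strichartz inequalities for the wave equation in general domains with boundary. \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{Keel} M. Keel. Global existence for critical power Yang--Mills--Higgs equations in $\R^{3+1}$. \emph{Comm. Partial Differential Equations} 22 (1997).

\bibitem{KM1} S. Klainerman and M. Machedon. Space-time estimates for null forms and the local existence theorem. \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{KM2} S. Klainerman and M. Machedon. On the Maxwell--Klein--Gordon equation with finite energy. \emph{Duke Math. J.} 74 (1994).

\bibitem{KM3} S. Klainerman and M. Machedon. Finite energy solutions of the Yang--Mills equations in $\R^{3+1}$. \emph{Ann. of Math.} 142 (1995).

\bibitem{Li} H. Lindblad. Counterexamples to local existence for semi-linear wave equations. \emph{Amer. J. Math.} 118 (1996).

\bibitem{Oh} S.-J. Oh. Finite energy global well-posedness of the Yang--Mills equations on $\R^{1+3}$: an approach using the Yang--Mills heat flow. \emph{Duke Math. J.} 164 (2015).

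\bibitem{SchS} G. Schwarz and J. \'Sniatycki. Yang--Mills and Dirac fields in a bag, existence and uniqueness theorems. \emph{Comm. Math. Phys.} 168 (1995).

\bibitem{ShS} J. Shatah and M. Struwe. Regularity results for nonlinear wave equations. \emph{Ann. of Math.} 138 (1993).

\bibitem{SmS} H. F. Smith and C. D. Sogge. Null form estimates for $(1/2,1/2)$ symbols and local existence for a quasilinear Dirichlet-wave equation. \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{So} C. D. Sogge. Eigenfunction and Bochner Riesz estimates on manifolds with boundary. \emph{Math. Res. Lett.} 9 (2002).

\bibitem{Tao} T. Tao. Local well-posedness of the Yang--Mills equation in the temporal gauge below the energy norm. \emph{J. Differential Equations} 189 (2003).

\bibitem{Tat} D. Tataru. On the regularity of boundary traces for the wave equation. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 26 (1998).

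\bibitem{Tay} M. E. Taylor. \emph{Partial Differential Equations I: Basic Theory}. Second edition, Springer, 2011.

\bibitem{Uh} K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{We} K. Wehrheim. \emph{Uhlenbeck Compactness}. European Mathematical Society, 2004.

\end{thebibliography}

\end{document}
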